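\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}

\begin{document}

\title{Bounds for the Triple Product Property in Symmetric Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cohn--Umans method bounds the exponent $\omega$ of matrix multiplication by finding subsets of a finite group with the triple product property. We prove that any three such subsets of $S_n$ satisfy
\[
|X||Y||Z|\leq (n!)^{3/2}e^{-c\sqrt n}
\]
for large $n$, where $c>0$ is absolute, and we prove the corresponding bound for simultaneous triples. It follows that the method cannot give $\omega=2$ in symmetric or alternating groups. The proof carries the slice rank method over to the group algebra of $S_n$ in characteristic $p\approx3.75\sqrt n$. We also show that a subset of $S_n$ with no solution to $xz=y^2$ in distinct elements has density at most $e^{-c'\sqrt n}$, and similarly for longer equations.
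\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group. A family of triples $(X_t,Y_t,Z_t)$ of non-empty subsets of $G$ has the \emph{simultaneous triple product property} (STPP) if, for $x\in X_t$, $y\in Y_t$, $y'\in Y_u$, $z\in Z_u$, $z'\in Z_v$ and $x'\in X_v$, the equation
\begin{equation}\label{eq:stpp}
(x^{-1}y)(y'^{-1}z)(z'^{-1}x')=1
\end{equation}
holds only when $t=u=v$, $x=x'$, $y=y'$ and $z=z'$. For a single triple this is called the \emph{triple product property}. Cohn and Umans \cite{CU}, and for families Cohn, Kleinberg, Szegedy and Umans \cite{CKSU}, proved that the inequality
\begin{equation}\label{eq:CU}
\sum_t\left(|X_t||Y_t||Z_t|\right)^{\tau/3}\leq\sum_{\chi}\chi(1)^{\tau}
\end{equation}
holds at $\tau=\omega$, where $\chi$ runs over the irreducible complex characters of $G$. Upper bounds for $\omega$ come from families that violate \eqref{eq:CU} for $\tau$ close to $2$. At $\tau=2$ the inequality is the elementary packing bound
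\[
\sum_t\left(|X_t||Y_t||Z_t|\right)^{2/3}\leq|G|,
\]
so a useful family must come close to attaining it.

The symmetric groups were among the first candidates. Cohn and Umans \cite{CU} found triples of Young subgroups of $S_n$ with
\[
|X||Y||Z|=(n!)^{3/2-o(1)}.
\]
Since $S_n$ has $e^{\Theta(\sqrt n)}$ irreducible characters, the relevant scale is $e^{\sqrt n}$, and triples with
\[
|X||Y||Z|\geq(n!)^{3/2}e^{-o(\sqrt n)}
\]
would prove that $\omega=2$.

Several other classes of groups have been excluded. Building on the work of Croot, Lev and Pach \cite{CLP} and Ellenberg and Gijswijt \cite{EG}, Blasiak et al.\ \cite{BCCGNSU} ruled out abelian groups of bounded exponent, and Sawin \cite{Sawin} ruled out powers of a fixed group. Blasiak, Church, Cohn, Grochow and Umans \cite{BCCGU} treated large classes of nilpotent groups. They also showed that triples of Young subgroups cannot succeed, and left open the case of arbitrary subsets of $S_n$. Later, Blasiak, Cohn, Grochow, Pratt and Umans \cite{BCGPU} used quasirandomness to exclude the finite groups of Lie type. For $A_n$ their argument saves only a power of $n$, and so the alternating groups remained as the last infinite family of simple groups.

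We settle this case. A \emph{matching} in $G$ is a family of triples $(u_\alpha,v_\alpha,w_\alpha)$ of elements of $G$ such that $u_\alpha v_\beta w_\gamma=1$ if and only if $\alpha=\beta=\gamma$.

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $n\geq n_0$ and $m\geq1$, and let $G$ be $S_n^m$ or $A_n^m$. Then every STPP family in $G$ satisfies
\[
\sum_t\left(|X_t||Y_t||Z_t|\right)^{2/3}\leq|G|e^{-cm\sqrt n},
\]
and every matching in $G$ has at most $|G|e^{-cm\sqrt n}$ triples.
\end{thm}

\begin{cor}\label{cor:omega}
There is an absolute constant $\varepsilon>0$ such that every STPP family in the groups of Theorem \ref{thm:main} satisfies \eqref{eq:CU} for all $2\leq\tau\leq2+\varepsilon$. These groups therefore cannot give a bound better than $\omega\leq2+\varepsilon$.
\end{cor}

Together with \cite{BCGPU} and the classification of finite simple groups, this gives:

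\begin{cor}\label{cor:simple}
There is an absolute constant $\varepsilon'>0$ such that no triple with the triple product property in a finite simple group gives, through \eqref{eq:CU}, a bound better than $\omega\leq2+\varepsilon'$.
\end{cor}

Our constants are very small, and we do not exclude that symmetric groups give some non-trivial bound for $\omega$.

The proof resembles the \emph{partition rank method} \cite{NaslundPartition}, as Naslund \cite{NaslundEGZ} applied it to the Erd\H{o}s--Ginzburg--Ziv constant. There the variables of an indicator tensor are gathered into at least three blocks. In each term of the expansion some block carries at most a third of the degree and is split off, and the blocks of low degree are counted by Markov's inequality. In Theorem \ref{thm:main} the blocks are the three brackets in \eqref{eq:stpp}, so the rank involved is Tao's slice rank \cite{Tao} in these blocks, as in \cite{BCCGNSU}.

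The main difficulty is to find a substitute for the degree of a polynomial. We start from the Brundan--Kleshchev grading of $\F_pS_n$ \cite{BK1} and let $p$ grow with $n$. For $p\approx3.75\sqrt n$, a typical Young diagram has $\gg\sqrt n$ hooks of length $p$, and yet it occupies only two rows of the $p$-abacus. After a change of grading, the degree on almost all of the algebra is then distributed like a shifted sum of independent signs.

\subsection{Equations in distinct variables}
The same method gives an analogue of Roth's theorem.

\begin{thm}\label{thm:distinct}
Let $k\geq3$, and let $a_1,\dots,a_k$ be non-zero integers with sum $0$. There is a constant $c'>0$, depending on the $a_j$, such that the following holds for large $n$. If $\mathcal A\subset S_n$ contains no $k$ distinct elements with
\begin{equation}\label{eq:word}
x_1^{a_1}x_2^{a_2}\cdots x_k^{a_k}=1,
\end{equation}
then $|\mathcal A|\leq n!\,e^{-c'\sqrt n}$.
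\end{thm}

The case $(a_1,a_2,a_3)=(1,1,-2)$ is the equation $xz=y^2$. It was studied in general finite groups by Sanders \cite{Sanders}, and in symmetric groups by Keevash and Lifshitz \cite{KL}, using analytic methods. Our proof uses a cyclic version of the signed sum of delta functions from \cite{NaslundEGZ}.

\subsection*{Outline:}
Section \ref{sec:reduction} states the algebraic result on which both theorems rest, Proposition \ref{prop:main}. Section \ref{sec:partition} turns it into bounds for partition rank, matchings and STPP families. Section \ref{sec:Sn} proves the proposition, Theorem \ref{thm:main} and the two corollaries. Section \ref{sec:distinct} proves Theorem \ref{thm:distinct}.

\section{Reduction to Cube-Zero Subspaces}\label{sec:reduction}

Let $\F$ be a field. Call a subspace $V$ of the group algebra $\F G$ \emph{cube-zero} if $v_1v_2v_3=0$ for all $v_1,v_2,v_3\in V$. The use of large subspaces with zero product in combinatorics is due to Petrov \cite{Petrov}; see also \cite{BCCGU,Sawin}.

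\begin{prop}\label{prop:main}
There is an absolute constant $c_0>0$ such that, for all large $n$ and every prime $p$ with $3.7\sqrt n\leq p\leq3.8\sqrt n$, the algebra $\F_pS_n$ has a cube-zero subspace of codimension at most $n!\,e^{-c_0\sqrt n}$.
\end{prop}

Such primes exist for large $n$ by the prime number theorem. The following lemma passes to subgroups and powers.

\begin{lem}\label{lem:powers}
Suppose that $\F G$ has a cube-zero subspace $V$ of codimension $\theta|G|$.
\begin{enumerate}
\item For every subgroup $H\leq G$, the algebra $\F H$ has a cube-zero subspace of codimension at most $\theta|G|$.
\item The algebra $\F[G^m]$ has a cube-zero subspace of codimension at most $(2\theta^{1/3})^m|G|^m$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take $V\cap\F H$. For (2), extend a basis of $V$ to a basis of $\F G$, and consider the product basis of $(\F G)^{\otimes m}$. Take the span of the basis elements that have more than $2m/3$ factors in $V$. Any three of them have a common position in which all three factors lie in $V$, so their product is zero. The proportion of basis elements with at least $m/3$ factors outside $V$ is at most $2^m\theta^{m/3}$.
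\end{proof}

\section{The Partition Rank}\label{sec:partition}

\begin{defn}[\cite{NaslundPartition}]
A non-zero function of $k$ variables has \emph{partition rank} $1$ if the variables can be divided into two non-empty sets so that the function is a product of a function of the first set and a function of the second. The partition rank of $F$ is the least number of such functions with sum $F$.
\end{defn}

Write $\delta(x_1,\dots,x_k)$ for the indicator of $x_1=\cdots=x_k$.

\begin{lem}[{\cite[Lemma 11]{NaslundPartition}}]\label{lem:diagonal}
For a finite set $I$ and $k\geq2$, the function $\delta(x_1,\dots,x_k)$ on $I^k$ has partition rank $|I|$ over every field.
\end{lem}

For the rest of this section, suppose that $\F G$ has a cube-zero subspace $V$ of codimension $r$.

\begin{lem}\label{lem:blocks}
There are functions $\varphi_s:G\to\F$ and $h_{j,s}:G^2\to\F$ such that, for all $u,v,w\in G$,
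\begin{equation}\label{eq:blocks}
\one[uvw=1]=\sum_{s=1}^r\Big(\varphi_s(u)h_{1,s}(v,w)+\varphi_s(v)h_{2,s}(u,w)+\varphi_s(w)h_{3,s}(u,v)\Big).
\end{equation}
In particular, divide some variables into three non-empty blocks. Let $u,v,w$ be $G$-valued functions of the first, second and third block, and let $D$ be a product of functions each of which depends on a single block. Then $D\cdot\one[uvw=1]$ has partition rank at most $3r$.
\end{lem}

\begin{proof}
Let $\pi$ be a linear projection of $\F G$ onto $V$, and write $g-\pi g=\sum_{s=1}^r\varphi_s(g)b_s$, where the $b_s$ form a basis of $\ker\pi$. Since $(\pi u)(\pi v)(\pi w)=0$, we have
\[
uvw=(u-\pi u)vw+(\pi u)(v-\pi v)w+(\pi u)(\pi v)(w-\pi w).
\]
Taking the coefficient of the identity gives \eqref{eq:blocks}. After multiplication by $D$, each of the $3r$ terms is still a function of one block times a function of the other two.
\end{proof}

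Lemmas \ref{lem:diagonal} and \ref{lem:blocks} show at once that
\begin{equation}\label{eq:matching}
\text{every matching in $G$ has at most $3r$ triples.}
\end{equation}

For an STPP family, the indicator of \eqref{eq:stpp} is the product $\delta(x,x')\delta(y,y')\delta(z,z')$. This has partition rank $1$, but it has no short decomposition along the three brackets of \eqref{eq:stpp}. We prove this by the leading term argument of Sawin and Tao \cite{SawinTao}; compare \cite{BCCGNSU,BCCGU}.

\begin{lem}\label{lem:stpp}
Every STPP family in $G$ satisfies
\[
\sum_t\left(|X_t||Y_t||Z_t|\right)^{2/3}\leq3(3r)^{1/3}|G|^{2/3}.
\]
\end{lem}

\begin{proof}
Regard all the sets $X_t,Y_t,Z_t$ as formally disjoint, and put
\[
I_1=\bigsqcup_tX_t\times Y_t,\qquad I_2=\bigsqcup_tY_t\times Z_t,\qquad I_3=\bigsqcup_tZ_t\times X_t.
\]
By the STPP, the map $(a,b)\mapsto a^{-1}b$ is injective on each $I_j$, so $|I_j|\leq|G|$. Let $W_j$ be the space of functions $f:I_j\to\F$ such that $\sum f(a,b)\varphi_s(a^{-1}b)=0$ for all $s$. It has codimension at most $r$. By \eqref{eq:blocks} and the STPP, all $f_j\in W_j$ satisfy
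\begin{equation}\label{eq:triangles}
\sum_t\ \sum_{(x,y,z)\in X_t\times Y_t\times Z_t}f_1(x,y)f_2(y,z)f_3(z,x)=0.
\end{equation}

Assign rationally independent real numbers $\rho(a)$ to the elements of all the sets, and give the pair $(a,b)$ the weight $\rho(a)-\rho(b)$. The weights on each $I_j$ are distinct, and the three sides of a triangle $(x,y,z)$ in \eqref{eq:triangles} have total weight $0$. Call a pair in $I_j$ \emph{leading} if it is the heaviest pair in the support of some $f\in W_j$. By Gaussian elimination there are $\dim W_j$ leading pairs, so the set $N_j$ of the other pairs has size at most $r$.

Suppose that all three sides of some triangle are leading, and choose corresponding functions $f_1,f_2,f_3$. Any triangle contributing to \eqref{eq:triangles} has sides no heavier than these, and it has the same total weight. So exactly one triangle contributes, which is impossible. Thus every triangle has a side in $N_1\cup N_2\cup N_3$.

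It follows that for each $t$ there is a $j$ such that $N_j$ contains at least a third of the $t$-th part of $I_j$. For fixed $j$, the parts of $I_j$ belonging to these $t$ have total size at most $3r$. Write
\[
(|X_t||Y_t||Z_t|)^{2/3}=(|X_t||Y_t|)^{1/3}(|Y_t||Z_t|)^{1/3}(|Z_t||X_t|)^{1/3}.
\]
By H\"older's inequality, these $t$ contribute at most $(3r)^{1/3}|G|^{2/3}$. Now sum over $j$.
\end{proof}

\section{Bounds for $S_n$}\label{sec:Sn}

Throughout this section $n$ is large, $p$ is a prime with $3.7\sqrt n\leq p\leq3.8\sqrt n$, and $L=\lfloor2.1\sqrt n\rfloor$. We record a partition $\lambda$ by its set of \emph{beads}
\[
\beta(\lambda)=\{\lambda_j-j:\ j\geq1\}\subset\Z.
\]
The other integers are its \emph{gaps}. The largest bead is $\lambda_1-1$, and the smallest gap is $-\lambda_1'$, where $\lambda'$ is the conjugate partition. The number of non-negative beads and the number of negative gaps both equal the side of the Durfee square, which is at most $\sqrt{|\lambda|}$. Put
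\[
h(\lambda)=\#\{x\in\beta(\lambda):\ x-p\notin\beta(\lambda)\}.
\]
We say that a partition $\lambda$ of $n$ is \emph{typical} if
\[
\lambda_1\leq L,\qquad\lambda_1'\leq L,\qquad h(\lambda)\geq\sqrt n/6000.
\]

\subsection{Counting partitions}
Let $\dim\lambda$ be the number of standard tableaux of shape $\lambda$.

\begin{lem}\label{lem:typical}
There is an absolute constant $c_1>0$ such that
\[
\sum_{\lambda\vdash n\ \mathrm{not\ typical}}(\dim\lambda)^2\leq n!\,e^{-c_1\sqrt n}.
\]
\end{lem}

We use two published results. The Poissonized Plancherel measure gives each partition $\lambda$ the probability $e^{-n}n^{|\lambda|}(\dim\lambda/|\lambda|!)^2$. Borodin, Okounkov and Olshanski \cite{BOO} proved that under this measure $\beta(\lambda)$ is a determinantal process, whose kernel is the orthogonal projection
\[
K(x,y)=\sum_{s\geq1}J_{x+s}(2\sqrt n)J_{y+s}(2\sqrt n),
\]
where $J_m$ is the Bessel function. The restriction of such a process to a finite set is strongly Rayleigh \cite{BBL}. Pemantle and Peres \cite[Theorem 3.2]{PP} proved that for a strongly Rayleigh measure with $\bar N$ points on average, and a function $f$ that changes by at most $1$ when one point is added,
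\begin{equation}\label{eq:PP}
\Prob\left(|f-\mathbb Ef|>a\right)\leq5\exp\left(-\frac{a^2}{16(a+2\bar N)}\right).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:typical}]
The event $|\lambda|=n$ has probability at least $1/(3\sqrt n)$, and conditioning on it gives the probabilities $(\dim\lambda)^2/n!$. It is therefore enough to show that each of the three conditions fails with probability $e^{-\Omega(\sqrt n)}$ under the Poissonized measure.

Let $\xi$ be the random integer with $\Prob(\xi=m)=J_m(2\sqrt n)^2$, so that $K(x,x)=\Prob(\xi>x)$. The addition formula for Bessel functions gives, for $t\geq0$,
\[
\mathbb Ee^{it\xi}=J_0\left(4\sqrt n\sin\tfrac t2\right),\qquad
\mathbb Ee^{t\xi}=I_0\left(4\sqrt n\sinh\tfrac t2\right)\leq e^{4\sqrt n\sinh(t/2)}.
\]
Since $4\sinh\frac14<1.011$, Markov's inequality with $t=\frac12$ yields
\[
\Prob(\lambda_1>L)\leq\sum_{x\geq L}\Prob(\xi>x)\leq e^{1.011\sqrt n}\sum_{x\geq L}e^{-(x+1)/2}\leq3e^{-0.039\sqrt n}.
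\]
The same bound holds for $\lambda_1'$ by symmetry.

The characteristic function of $\xi/\sqrt n$ tends to $J_0(2t)$, so $\xi/\sqrt n$ converges to the arcsine law on $[-2,2]$. Let $I$ be the set of integers in $[1.85\sqrt n,1.9\sqrt n]$. For $x\in I$ and $y=x-p$ we have $y\geq-1.95\sqrt n$, and so for large $n$
\[
K(x,x)\geq\Prob(\xi>1.9\sqrt n)\geq0.1,\qquad1-K(y,y)\geq\Prob(\xi\leq-1.95\sqrt n)\geq0.07.
\]
Hence
\[
\Prob\big(x\in\beta(\lambda),\ y\notin\beta(\lambda)\big)=K(x,x)\big(1-K(y,y)\big)+K(x,y)^2\geq0.007.
\]
Let $f\leq h(\lambda)$ be the number of $x\in I$ for which this event occurs. Then $\mathbb Ef\geq\sqrt n/3000$. Apply \eqref{eq:PP} on the set $I\cup(I-p)$, with $\bar N\leq\sqrt n$ and $a=\sqrt n/6000$.
\end{proof}

\subsection{The grading}
Adding to $\lambda$ a box of content $x$ (column minus row) moves a bead from $x-1$ to $x$. The \emph{residue} of this step is $x\bmod p$. Its \emph{degree} is the number of addable boxes minus the number of removable boxes that have the same residue and lie below it, namely
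\begin{equation}\label{eq:degree}
\sum_{j\geq1}\Big(\one[x-1-jp\in\beta(\lambda)]-\one[x-jp\in\beta(\lambda)]\Big).
\end{equation}
For $0\leq i<p$, define an operator $f_i$ on the free $\Z[q,q^{-1}]$-module spanned by all partitions: $f_i\lambda$ is the sum, over all steps of residue $i$, of $q^{\mathrm{degree}}$ times the new partition. For $\bi=(i_1,\dots,i_n)$, put $f_\bi=f_{i_n}\cdots f_{i_1}\varnothing$. The coefficient of $\lambda$ in $f_\bi$ is thus a sum of powers of $q$, one for each standard tableau of shape $\lambda$ with residue sequence $\bi$.

Let $R=\F_pS_n$. Its simple modules $D^\mu$ are absolutely simple, and are indexed by the $p$-restricted partitions $\mu$ of $n$. Let $P^\mu$ be the projective cover of $D^\mu$. The next statement collects the facts we need from Brundan and Kleshchev \cite{BK1,BK2}, Brundan, Kleshchev and Wang \cite{BKW}, and Hu and Mathas \cite{HM}.

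\begin{thm}[\cite{BK1,BK2,BKW,HM}]\label{thm:graded}
There are $\Z$-gradings on $R$ and on the modules $P^\mu$, and Laurent polynomials $d_{\lambda\mu}(q)$ and $m_{\mu,\bi}(q)$ with non-negative integer coefficients, with the following properties. Write $G_\mu=\sum_{\lambda\vdash n}d_{\lambda\mu}(q)\lambda$.
\begin{enumerate}
\item[(a)] The square matrix $(d_{\lambda\mu}(q))$, with $\lambda$ and $\mu$ both $p$-restricted, is unitriangular with respect to dominance.
\item[(b)] $m_{\mu,\bi}(q)=m_{\mu,\bi}(q^{-1})$ and $\sum_\bi m_{\mu,\bi}(1)=\dim D^\mu$.
\item[(c)] $f_\bi=\sum_\mu m_{\mu,\bi}(q)G_\mu$ for every $\bi$.
\item[(d)] The graded dimension of $\operatorname{Hom}_R(P^\mu,P^\nu)$ is $c_{\mu\nu}(q)=\sum_\lambda d_{\lambda\mu}(q)d_{\lambda\nu}(q)$.
\end{enumerate}
\end{thm}

Here the $d_{\lambda\mu}$ are the graded decomposition numbers, the $m_{\mu,\bi}$ form the graded character of $D^\mu$, and (c) is the graded character formula for Specht modules. Summing (c) over $\bi$ at $q=1$ gives
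\begin{equation}\label{eq:dim}
\dim\lambda=\sum_\mu d_{\lambda\mu}(1)\dim D^\mu.
\end{equation}

We do not use the given grading of $R$ directly. As an ungraded module, $R$ is isomorphic to $P=\bigoplus_\mu(P^\mu)^{\oplus\dim D^\mu}$, and so $R\cong\operatorname{End}_R(P)^{\mathrm{op}}$. The gradings of the $P^\mu$ make this a graded algebra, and from now on $R$ carries this new grading. The projections onto the summands indexed by $\mu$ are orthogonal idempotents $e_\mu$ of degree $0$ with sum $1$, and
\begin{equation}\label{eq:regrade}
e_\mu Re_\nu\ \text{ has graded dimension }\ (\dim D^\mu)(\dim D^\nu)\,c_{\mu\nu}(q).
\end{equation}

\subsection{Cup diagrams}
We now compute most of the $G_\mu$. The calculus that follows is that of Khovanov's arc algebras \cite{Khovanov}, as developed by Brundan and Stroppel \cite{BS}. Formulas of a similar hypercube shape for $q$-decomposition numbers appear in \cite{CMT}. We give proofs, since we need the calculus in characteristic $p$ and must control the residue $0$.

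Suppose that $\lambda_1,\lambda_1'\leq p$. Then all integers below $-p$ are beads and all integers from $p$ onwards are gaps. For $0\leq j<p$, \emph{runner} $j$ consists of the \emph{lower} position $j-p$ and the \emph{upper} position $j$. Label it
\[
\circ\ \text{(no bead)},\qquad\times\ \text{(two beads)},\qquad\vee\ \text{(lower bead only)},\qquad\wedge\ \text{(upper bead only)}.
\]
Runners labelled $\vee$ or $\wedge$ are called \emph{single}. The number of labels $\wedge$ is $h(\lambda)$. Every sequence of labels with equally many $\circ$ and $\times$ comes from a unique partition.

\begin{defn}
A \emph{cup diagram} $C$ marks each runner as $\circ$, $\times$ or single, with equally many $\circ$ and $\times$, and joins some disjoint pairs of single runners by non-crossing \emph{cups}. The remaining single runners are \emph{rays}, and no ray may lie between the ends of a cup. An \emph{orientation} of $C$ is a partition with the same labels $\circ$ and $\times$, in which each ray is labelled $\vee$ and each cup has one end $\vee$ and one end $\wedge$. Its degree $\deg_C\lambda$ is the number of cups whose right end is $\wedge$. Put
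\[
v_C=\sum_{\lambda\ \text{an orientation of}\ C}q^{\deg_C\lambda}\lambda.
\]
\end{defn}

The number of cups of $C$ equals $h(\lambda)$ for each orientation $\lambda$, and exactly one orientation has degree $0$.

\begin{lem}\label{lem:action}
Let $C$ be a cup diagram having an orientation $\lambda$ with $|\lambda|\leq n$ and $\lambda_1,\lambda_1'\leq L$. Then each $f_iv_C$ is $0$, $v_{C'}$ or $(q+q^{-1})v_{C'}$ for some cup diagram $C'$.
\end{lem}

\begin{proof}
First let $1\leq i<p$. Then $f_i$ moves a bead from runner $i-1$ to runner $i$, either between the lower or between the upper positions. By \eqref{eq:degree}, a lower move has degree $0$. The degree of an upper move is the number of lower beads on runner $i-1$ minus the number on runner $i$. So $f_i$ acts on the labels of these two runners by
\begin{gather*}
(\times,\circ)\mapsto(\wedge,\vee)+q(\vee,\wedge),\qquad(s,\circ)\mapsto(\circ,s),\qquad(\times,s)\mapsto(s,\times),\\
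(\wedge,\vee)\mapsto q^{-1}(\circ,\times),\qquad(\vee,\wedge)\mapsto(\circ,\times),
\end{gather*}
where $s\in\{\vee,\wedge\}$, and it annihilates all other pairs. The rules in the first line create a cup, or slide a ray or the end of a cup by one place. It remains to treat the case in which both runners are single.

If both are rays, the result is $0$. If they are joined by a cup, that cup is removed and the vector is multiplied by $q^{-1}+q$. If one is a ray and the other is joined to a runner $a$, then only the orientation of this cup with $\vee$ at $a$ survives. Its coefficient is $1$ if $a>i$, and $q\cdot q^{-1}=1$ if $a<i-1$. So $a$ becomes a ray, and it lies under no cup.

Finally, suppose that $i-1$ is joined to $a$ and $i$ is joined to $b$. Two of the four orientations of these cups survive. The table lists the resulting labels of $a$ and $b$, read from left to right, with their coefficients.
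\[
\begin{array}{c|cc}
&(i-1,i)=(\wedge,\vee)&(i-1,i)=(\vee,\wedge)\\\hline
a<i-1<i<b&q^2\cdot q^{-1}\,(\vee,\wedge)&(\wedge,\vee)\\
i-1<i<b<a&q\cdot q^{-1}\,(\wedge,\vee)&q\,(\vee,\wedge)\\
b<a<i-1<i&q\cdot q^{-1}\,(\wedge,\vee)&q\,(\vee,\wedge)
\end{array}
\]
In every row the sum is $(\wedge,\vee)+q(\vee,\wedge)$. The two cups are thus replaced by a single cup joining $a$ and $b$, which crosses no cup and covers no ray.

Now let $i=0$. We claim that runner $0$ is $\times$ or a ray in $C$, and that runner $p-1$ is $\circ$ or a ray. In $\lambda$, the runners $j<p-L$ have a lower bead, and the runners $j\geq L$ have no upper bead. So all labels $\wedge$ lie in $[p-L,L-1]$, and $C$ has at most $2L-p$ cups. Also runner $0$ is not $\circ$, and runner $p-1$ is not $\times$.

Suppose that runner $0$ is the end of a cup. The other end is labelled $\wedge$ in $\lambda$, so it is at least $p-L$. Then no runner in $[0,p-L-1]$ is a ray. At most $\sqrt n$ of these runners have an upper bead. The others are labelled $\vee$, and so are ends of distinct cups. This gives
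\[
p-L-\sqrt n\leq2L-p,
\]
which is false because $2p\geq7.4\sqrt n$ and $3L+\sqrt n\leq7.3\sqrt n$. If runner $p-1$ is the end of a cup, the same inequality follows from the runners in $[L,p-1]$, at most $\sqrt n$ of which lack a lower bead. This proves the claim.

Consequently, in \emph{every} orientation of $C$, the position $-p$ is a bead and $p-1$ is a gap. The only possible step of residue $0$ is then the move from $-1$ to $0$, and it has degree $0$ by \eqref{eq:degree}. If runners $0$ and $p-1$ are both rays, it turns them into $\times$ and $\circ$ respectively. Otherwise $f_0v_C=0$.
\end{proof}

Let $M$ be the set of $\mu$ such that $d_{\lambda\mu}\neq0$ for some typical $\lambda$.

\begin{lem}\label{lem:projective}
If $\mu\in M$, then $G_\mu=v_C$ for a cup diagram $C$ with at least $\sqrt n/6000$ cups.
\end{lem}

\begin{proof}
Choose a typical $\lambda$ with $d_{\lambda\mu}\neq0$, and choose $\bi$ with $m_{\mu,\bi}\neq0$. By (c) and positivity, $\bi$ is the residue sequence of a standard tableau of shape $\lambda$. The shape formed by its first $t$ boxes has at most $L$ rows and columns, and it occurs in $f_{i_t}\cdots f_{i_1}\varnothing$. Start from $\varnothing$, whose diagram consists of $p$ rays, and apply Lemma \ref{lem:action} $n$ times. This gives
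\[
\sum_\nu m_{\nu,\bi}(q)G_\nu=f_\bi=(q+q^{-1})^\ell v_C
\]
for some $\ell\geq0$ and some cup diagram $C$ that has $\lambda$ as an orientation. In particular $C$ has $h(\lambda)\geq\sqrt n/6000$ cups.

By (a) we may write $m_{\nu,\bi}=(q+q^{-1})^\ell b_\nu$ with $b_\nu\in\Z[q,q^{-1}]$, and then
\[
\sum_\nu b_\nu(q)G_\nu=v_C.
\]
If $b_\nu\neq0$, then $b_\nu(1)=2^{-\ell}m_{\nu,\bi}(1)$ is a positive integer. Fix such a $\nu$, and compare coefficients of the partition $\nu$ at $q=1$. On the right the coefficient is at most $1$. On the left $b_\nu G_\nu$ contributes at least $1$, and all contributions are non-negative. Hence $\nu$ is an orientation of $C$, and it occurs in no other $G_{\nu'}$ with $b_{\nu'}\neq0$. It follows that $b_\nu(q)=q^{\deg_C\nu}$, and the symmetry in (b) forces $\deg_C\nu=0$. Only one orientation has degree $0$, so only one $b_\nu$ is non-zero. As $b_\mu\neq0$, we conclude that $G_\mu=v_C$.
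\end{proof}

For $\mu\in M$, let $w(\mu)$ be the number of cups in this diagram.

\begin{lem}\label{lem:cartan}
Let $\mu,\nu\in M$ and suppose that $c_{\mu\nu}\neq0$. Then $w(\mu)=w(\nu)=w$, and
\[
c_{\mu\nu}(q)=q^w(q+q^{-1})^g\qquad\text{for some }0\leq g\leq w.
\]
\end{lem}

\begin{proof}
Let $G_\mu=v_C$ and $G_\nu=v_{C'}$. By (d), $c_{\mu\nu}$ is the sum of $q^{\deg_C\lambda+\deg_{C'}\lambda}$ over the common orientations $\lambda$. At least one exists, so $C$ and $C'$ have the same single runners and the same number $w$ of cups.

Place the single runners on a horizontal line. Draw $C$ below the line and $C'$ above it, with cups as semicircles and rays as vertical half-lines. We obtain $g\leq w$ disjoint simple closed curves, together with some simple paths that begin and end with a ray. Reading $\wedge$ as up and $\vee$ as down, a common orientation is a way of directing all these curves so that every ray points down. Each path has exactly one admissible direction, in which it enters from above and leaves below. Each closed curve has two.

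The exponent $\deg_C\lambda+\deg_{C'}\lambda$ counts the semicircles that are traversed anticlockwise. There are $2w$ semicircles, and each turns through $\pm\pi$. So the exponent is $w$ plus the total turning divided by $2\pi$. By the theorem of turning tangents, a closed curve turns through $2\pi$ in one direction and through $-2\pi$ in the other. A path turns through $0$, as one sees by closing it up far away, once on the left and once on the right. The formula follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Define
\[
V=\bigoplus_{\mu,\nu\in M}\ \bigoplus_{j>2w(\mu)/3}(e_\mu Re_\nu)_j,
\]
where the subscript denotes the homogeneous part of degree $j$.

Suppose that three elements, each from one of these summands, have a non-zero product. They must lie in $e_\mu Re_\nu$, $e_\nu Re_\rho$ and $e_\rho Re_\sigma$ for some $\mu,\nu,\rho,\sigma\in M$. By Lemma \ref{lem:cartan}, these four partitions have the same value $w$. The product then lies in $e_\mu Re_\sigma$ and has degree greater than $2w$. This is impossible by \eqref{eq:regrade} and Lemma \ref{lem:cartan}, and so $V$ is cube-zero.

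For $\mu,\nu\in M$, the degree of a random element of a homogeneous basis of $e_\mu Re_\nu$ is $w$ plus a sum of $g\leq w$ independent uniform signs. By Hoeffding's inequality, the proportion of basis elements with degree at most $2w/3$ is at most
\[
e^{-w/18}\leq e^{-\sqrt n/108000}.
\]
It remains to count the summands in which $\mu$ or $\nu$ lies outside $M$. By \eqref{eq:regrade}, (d) and \eqref{eq:dim},
\[
\sum_{\mu\notin M}\sum_\nu\dim e_\mu Re_\nu=\sum_\lambda\dim\lambda\sum_{\mu\notin M}d_{\lambda\mu}(1)\dim D^\mu.
\]
The inner sum on the right vanishes when $\lambda$ is typical, and it is always at most $\dim\lambda$. By Lemma \ref{lem:typical}, the total is at most $n!\,e^{-c_1\sqrt n}$. The same holds with $\mu$ and $\nu$ exchanged. Therefore
\[
\operatorname{codim}V\leq n!\left(e^{-\sqrt n/108000}+2e^{-c_1\sqrt n}\right),
\]
which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
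By Proposition \ref{prop:main} and Lemma \ref{lem:powers}, for large $n$ the algebra $\F_pG$ has a cube-zero subspace of codimension
\[
r\leq\left(2\big(2e^{-c_0\sqrt n}\big)^{1/3}\right)^m|G|\leq|G|e^{-c_0m\sqrt n/4}.
\]
Lemma \ref{lem:stpp} and \eqref{eq:matching} now give the theorem with $c=c_0/13$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:omega}]
The number of partitions of $n$ is at most $e^{\pi\sqrt{2n/3}}$, so $G$ has at most $e^{3m\sqrt n}$ irreducible characters. For $\tau\geq2$, the power mean inequality gives
\[
\sum_\chi\chi(1)^\tau\geq|G|^{\tau/2}e^{-3m\sqrt n(\tau/2-1)}.
\]
On the other hand, by Theorem \ref{thm:main},
\[
\sum_t\left(|X_t||Y_t||Z_t|\right)^{\tau/3}\leq\Big(\sum_t\left(|X_t||Y_t||Z_t|\right)^{2/3}\Big)^{\tau/2}\leq|G|^{\tau/2}e^{-cm\sqrt n}.
\]
So \eqref{eq:CU} holds whenever $2\leq\tau\leq2+2c/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
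The same statement for finite groups of Lie type is proved in \cite{BCGPU}, and Corollary \ref{cor:omega} covers $A_n$ for $n\geq n_0$. In an abelian group $|X||Y||Z|\leq|G|$, so \eqref{eq:CU} holds for all $\tau\leq3$. By the classification, only finitely many simple groups remain. In each of them $|X||Y||Z|<|G|^{3/2}$ by \cite[Lemma 3.1]{CU}. Thus \eqref{eq:CU} is strict at $\tau=2$, and by continuity it holds on an interval beyond $2$.
\end{proof}

\section{Bounds for Equations in Distinct Variables}\label{sec:distinct}

Fix $a_1,\dots,a_k$ as in Theorem \ref{thm:distinct}, and put $a=\sum_j|a_j|$. Call $B\subset G$ \emph{separated} if the map $x\mapsto x^s$ is injective on $B$ for every $1\leq s\leq a$. Indices are read modulo $k$, and an \emph{arc} is a set of cyclically consecutive indices. Note that a cyclic shift of the factors does not change the solutions of \eqref{eq:word}.

In \cite{NaslundEGZ}, distinctness is imposed by a signed sum of products of delta functions, and the terms with one or two blocks are set aside. In a non-abelian group we can only merge neighbouring variables, so we use the signed sum that belongs to the cycle.

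\begin{lem}\label{lem:neighbours}
Let $p>k^2$, and suppose that $\F_pG$ has a cube-zero subspace of codimension $r$. If $B\subset G$ is separated and $|B|>3\cdot2^kr+k^2$, then \eqref{eq:word} has a solution in $B$ with $x_j\neq x_{j+1}$ for all $j$.
\end{lem}

\begin{proof}
Let $F:B^k\to\F_p$ be the indicator of \eqref{eq:word}. If there is no such solution, then
\begin{equation}\label{eq:sieve}
0=F\prod_{j}\big(1-\delta(x_j,x_{j+1})\big)=\sum_{E\subset\Z/k\Z}(-1)^{k-|E|}\delta_EF,
\end{equation}
where $\delta_E=\prod_{j\notin E}\delta(x_j,x_{j+1})$. Think of $E$ as a set of cuts in the cycle. Then $\delta_E$ forces the variables to be constant on each of the resulting arcs.

If $|E|\geq3$, choose three of the cuts. They divide the variables into three blocks, and every factor of $\delta_E$ depends on a single block. By Lemma \ref{lem:blocks}, $\delta_EF$ has partition rank at most $3r$.

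If $|E|\leq1$, then $\delta_EF=\delta(x_1,\dots,x_k)$.

If $|E|=2$, the exponents on the two arcs add up to $s$ and $-s$, and on the support of $\delta_E$ the equation becomes $x^s=y^s$. When $s=0$ we get $\delta_EF=\delta_E$, which has partition rank $1$. When $s\neq0$ we get $\delta_EF=\delta(x_1,\dots,x_k)$, because $B$ is separated. Let $N$ be the number of sets $E$ of this last kind. They include the $k$ pairs of cuts that isolate one variable, so $k\leq N\leq\binom k2$.

The diagonal terms in \eqref{eq:sieve} add up to $(-1)^k(N-k+1)\delta(x_1,\dots,x_k)$, and this coefficient is non-zero modulo $p$. Lemma \ref{lem:diagonal} now gives $|B|\leq3\cdot2^kr+k^2$, a contradiction.
\end{proof}

The other pairs of variables are handled by splicing solutions together, an idea used in vector spaces by Mimura and Tokushige \cite{MT}.

\begin{lem}\label{lem:splice}
Let $p$, $G$ and $r$ be as in Lemma \ref{lem:neighbours}. If $B\subset G$ is separated and contains no solution of \eqref{eq:word} in distinct elements, then $|B|\leq C_k(r+1)$, where $C_k$ depends only on $k$.
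\end{lem}

\begin{proof}
Call a family of solutions \emph{disjoint} if no element of $B$ occurs in two of them. Repeated use of Lemma \ref{lem:neighbours} gives a disjoint family of at least $(|B|-3\cdot2^kr-k^2)/k$ solutions in which neighbouring variables differ.

Suppose that we have a disjoint family of $\ell$ solutions, all of which satisfy a certain list of inequalities between variables. We show how to add an inequality $x_i\neq x_j$ to the list while keeping at least $(\ell-3r)/3$ disjoint solutions. Choose a third index $l$, and cut the remaining indices into two arcs, one containing $i$ and the other containing $j$. For a member $\alpha$ of the family, let $u_\alpha$ and $v_\alpha$ be the products along these arcs in cyclic order, and let $w_\alpha=x_l^{a_l}$. Then $u_\alpha v_\alpha w_\alpha=1$.

By \eqref{eq:matching}, among any $3r+1$ members there are $\alpha,\beta,\gamma$, not all equal, with $u_\alpha v_\beta w_\gamma=1$. If $\alpha=\beta$, then $w_\gamma=w_\alpha$, and so $\gamma=\alpha$ because $B$ is separated and the family is disjoint. Hence $\alpha\neq\beta$. Take the first arc from $\alpha$, the second from $\beta$, and $x_l$ from $\gamma$. By disjointness, this solution satisfies $x_i\neq x_j$ and all the earlier inequalities. Remove $\alpha,\beta,\gamma$ and repeat, as long as more than $3r$ members remain. This proves the assertion.

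After at most $\binom k2$ rounds all the inequalities are on the list, so the family must be empty by then. The bound for $|B|$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:distinct}]
Put $\eta=c_0/(2a)$ and $Q=\eta\sqrt n/\log n$. Let $\operatorname{cyc}(x)$ be the number of cycles of $x$. For a uniformly random $x\in S_n$ and a positive integer $t$,
\[
\mathbb E\,t^{\operatorname{cyc}(x)}=\binom{n+t-1}{t-1}\leq(n+1)^t.
\]
Markov's inequality with $t=\lceil n^{1/4}\rceil$ shows that, for large $n$, at most $n!\,e^{-\eta\sqrt n/5}$ permutations have more than $Q$ cycles. Let $\mathcal A_0$ be the set of elements of $\mathcal A$ with at most $Q$ cycles, and let $B$ be a maximal separated subset of $\mathcal A_0$.

For $y\in B$ and $1\leq s\leq a$, the permutation $y^s$ has at most $aQ$ cycles. Every $x$ with $x^s=y^s$ commutes with $y^s$, and so is determined by its values at one point of each of these cycles. There are therefore at most $n^{aQ}=e^{c_0\sqrt n/2}$ such $x$. By maximality,
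\[
|\mathcal A_0|\leq a\,e^{c_0\sqrt n/2}|B|.
\]
For large $n$ the prime in Proposition \ref{prop:main} exceeds $k^2$, and Lemma \ref{lem:splice} gives $|B|\leq C_k(n!\,e^{-c_0\sqrt n}+1)$. Thus, for large $n$,
\[
|\mathcal A|\leq n!\left(e^{-\eta\sqrt n/5}+2aC_ke^{-c_0\sqrt n/2}\right),
\]
and the theorem holds with $c'=\eta/6$.
\end{proof}

\end{document}
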